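\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{The rate of mixing in negatively curved polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $Y$ is a compact negatively curved polyhedron of dimension two, it is shown that its geodesic flow mixes in one of two ways, for the Bowen--Margulis measure and for every other H\"older Gibbs measure. When all vertex links have diameter $\pi$, the rate is exponential. In every other case it lies between $\exp(-t^{\kappa_2})$ and $\exp(-t^{\kappa_1})$, where $0<\kappa_1<\kappa_2<1$. No Diophantine or genericity assumption is made. The same dichotomy holds for the error term in the prime geodesic theorem. Applications include (A) stretched exponential, and no faster, mixing for negatively curved hyperbolic cone surfaces, (B) exponential mixing for compact quotients of hyperbolic buildings of any dimension and (C) the failure of exponential mixing for polyhedra of any dimension having a vertex link of diameter greater than $\pi$.
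\end{abstract}

\maketitle

\section{Introduction and preliminary results}

On a closed manifold of negative curvature the geodesic flow is exponentially mixing for the Liouville measure. This was proved by Dolgopyat \cite{Dol1} for surfaces, where it holds for all Gibbs measures, and by Liverani \cite{Liv} in general. For surfaces, Pollicott and Sharp \cite{PS} deduced a power saving in the count of closed geodesics. In singular spaces the qualitative theory is well developed. Charitos and Tsapogas \cite{CT} proved topological mixing for every compact negatively curved polyhedron which is not a graph. Mixing of the Bowen--Margulis measure was then obtained by Roblin \cite{Rob} and Ricks \cite{Ric}, and the Bernoulli property by Constantine, Lafont and Thompson \cite{CLT}. These results give no rate. For metric graphs the rate depends on Diophantine properties of the edge lengths and is never exponential, see \cite{Rue}, \cite{Pol1}, \cite{BPP}. The general criteria of \cite{Dol2} yield polynomial rates for Lipschitz observables. In this paper we find the type of decay for all negatively curved polyhedra of dimension two.

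Throughout, $Y=X/\Gamma$ is a compact, connected, geodesically complete, locally $CAT(-1)$ space, other than a point or a circle, and $X$ is its universal cover. The space $GX$ of geodesics carries the metric $\int e^{-|t|}d(g_1(t),g_2(t))\,dt$. The geodesic flow on $GY=GX/\Gamma$ is written $g\mapsto t\cdot g$, and $h$ is its topological entropy. A \textit{Gibbs measure} is the equilibrium state of a H\"older function on $GY$. The zero function gives the Bowen--Margulis measure.

\begin{definition}
The \textit{rate of mixing} of a Gibbs measure $\mu$ is
\[
R_\mu(t)=\sup\Bigl|\int f_1(g)f_2(t\cdot g)\,d\mu(g)-\int f_1\,d\mu\int f_2\,d\mu\Bigr|,
\]
the supremum being over $1$-Lipschitz functions $f_1,f_2:GY\to[-1,1]$. If $N(T)$ is the number of primitive closed orbits of length at most $T$, we set
\[
\mathcal E(T)=N(T)-\mathrm{li}(e^{hT}).
\]
\end{definition}

We call $Y$ a \textit{negatively curved polyhedron} if it is made of finitely many hyperbolic simplices, glued by isometries of faces. The simplices need not have the same dimension. Links carry their length metric, distinct components being at infinite distance. Thus every vertex link has diameter at least $\pi$. Our main result is the following.

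\begin{theorem}\label{main}
Let $Y$ be a negatively curved polyhedron of dimension two and $\mu$ a Gibbs measure.

(1) If every vertex link has diameter $\pi$, then for some $c>0$
\[
R_\mu(t)=O(e^{-ct})\quad\text{and}\quad\mathcal E(T)=O(e^{(h-c)T}).
\]

(2) Otherwise there exist $0<\kappa_1<\kappa_2<1$ such that, for all large $t$,
\[
\exp(-t^{\kappa_2})\le R_\mu(t)\le\exp(-t^{\kappa_1}).
\]
Moreover $\mathcal E(T)$ is $O(\exp(hT-T^{\kappa_1}))$ and is not $O(\exp(hT-T^{\kappa_2}))$.
\end{theorem}

\begin{remark}
Case (1) occurs exactly when every geodesic of $X$ lies in an isometrically embedded hyperbolic plane (lemma \ref{planes}), that is, when $X$ is a hyperbolic building in the metric sense. Hence exponential mixing, for a single Gibbs measure, characterizes buildings among two-dimensional polyhedra. So does a power saving in the prime geodesic theorem.
\end{remark}

Two of the three estimates hold for general spaces. Call $v\in Y$ a \textit{bottleneck} if all geodesics in some non-empty open subset of $GY$ pass through $v$.

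\begin{theorem}\label{general}
Let $\mu$ be a Gibbs measure on $GY$.

(a) If every geodesic of $X$ lies in an isometrically embedded hyperbolic plane, then the conclusions of theorem \ref{main}(1) hold.

(b) If $Y$ has a bottleneck, then for some $\kappa<1$ we have $R_\mu(t)\ge\exp(-t^\kappa)$ for all large $t$, and $\mathcal E(T)$ is not $O(\exp(hT-T^\kappa))$.
\end{theorem}

The main difficulty is the upper bound in theorem \ref{main}(2). At a bottleneck the stable and unstable laminations are jointly integrable, so the cancellation used in \cite{Dol1} is absent. At frequency $b$ one has to find cancellation among closed geodesics of length $O(\log\log b)$, instead of the usual $O(\log b)$. Write $|t|_{2\pi}$ for the distance from $t$ to $2\pi\mathbb Z$. We prove (theorem \ref{lengths}) that for \emph{every} large $b$ there is a closed geodesic whose length $\ell$ satisfies
\[
\ell\le C\log\log b\quad\text{and}\quad|b\ell|_{2\pi}\ge\tfrac14(\log b)^{-3}.
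\]
The proof combines a pigeonhole argument, of the kind used in the Prouhet--Tarry--Escott problem, with peak polynomials in the spirit of Borwein, Erd\'elyi and K\'os \cite{BEK}. It also uses an expression of hyperbolic distance as a logarithmic potential in $\mathbb R^3$.

The paper is organized as follows. The rest of this section recalls the symbolic model and the standard passage from transfer operators to rates, and then proves theorem \ref{general}(b). Section \ref{secexp} adapts Dolgopyat's argument to prove theorem \ref{general}(a). In section \ref{secstraight} we construct a large family of closed geodesics whose lengths are distances in the hyperbolic plane. These lengths are studied in section \ref{seclengths}. Theorem \ref{main} is proved in section \ref{secproof}, and section \ref{secappl} contains the applications. The letters $C,c$ denote positive constants which may change from line to line.

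\subsection{Preliminaries on the symbolic model}

We use the coding of \cite{CLT}, which is an instance of the construction of Bowen \cite{Bow} and Pollicott \cite{Pol2}. There are a mixing subshift of finite type $(\Sigma,\sigma)$, a H\"older function $\tau>0$ on $\Sigma$, and a H\"older surjection $\Pi$ from the suspension $\Sigma^\tau$ onto $GY$ which commutes with the flows and has these properties.
\begin{enumerate}
\item[(S1)] The fibres of $\Pi$ have bounded cardinality, and over a residual set they are single points.
\item[(S2)] Every Gibbs measure on $GY$ is the image of the suspension of the Gibbs measure $\nu$ of a H\"older function on $\Sigma$.
\item[(S3)] The numbers of primitive closed orbits of length at most $T$ of the two flows differ by $O(e^{h'T})$, where $h'<h$.
\end{enumerate}
(An irreducible shift is made mixing by inducing on one of its cyclic classes.) Passing to long blocks, we assume that each symbol determines the corresponding piece of geodesic up to a small error.

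Write a sequence as $py$, where the \textit{past} $p$ consists of the coordinates $n<0$ and the \textit{future} $y\in\Sigma^+$ of the others. The set of futures beginning with a word $w$ is $[w]$. For futures $y,y'$ with $y_0=y_0'$ and admissible pasts $p,p'$ put
\[
\Delta(p,p';y,y')=\sum_{n\in\mathbb Z}\bigl(\tau\sigma^n(py)-\tau\sigma^n(py')-\tau\sigma^n(p'y)+\tau\sigma^n(p'y')\bigr).
\]
Lift the four geodesics to $X$ so that they are close at time $0$. They join two points $\eta,\eta'\in\partial X$, given by $p,p'$, to two points $\xi,\xi'$, given by $y,y'$. A partial sum of $\Delta$ is an alternating sum of the lengths of four segments whose ends agree in pairs, up to an error tending to $0$. Therefore $\Delta$ is a cross ratio:
\begin{equation}\label{cross}
\Delta(p,p';y,y')=2\log\frac{d_o(\eta,\xi)\,d_o(\eta',\xi')}{d_o(\eta,\xi')\,d_o(\eta',\xi)}.
\end{equation}
Here $d_o$ is Bourdon's visual metric \cite{Bou} based at any $o\in X$. In particular $\Delta=0$ if the four lifts have a common point.

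The remaining notation makes sense for any H\"older suspension of a mixing subshift of finite type. The function $\tau$ is cohomologous to a H\"older function $\tau^+$ of the future \cite[Ch.~1]{PP}, with Birkhoff sums $\tau_n$. For each symbol $a$ fix a past $p^a$ which may precede it. Let $p^a_n$ be its last $n$ letters. The limit of $\tau_n(p^a_ny)-\tau_n(p^a_ny')$, for $y,y'\in[a]$, has the form $\chi(y)-\chi(y')$ with $\chi$ H\"older. Adding $\chi-\chi\sigma$ to $\tau^+$ makes this limit zero. Then for every word $u$ of length $n$ which may precede $y_0=y_0'$,
\begin{equation}\label{onesided}
\tau_n(uy)-\tau_n(uy')=\Delta(p^{u_0}u,p^{y_0};y,y').
\end{equation}

Let $\tau(w)$ be the minimum of $\sum_{k<|w|}\tau\sigma^k$ over the sequences whose future begins with $w$. Put $D(y,y')=e^{-\tau(w)}$, where $w$ is the longest common prefix of $y$ and $y'$. For a small fixed $\alpha>0$, let $|f|_\alpha$ be the H\"older seminorm for the ultrametric $D$, and let $\|f\|=\|f\|_\infty+|f|_\alpha$. The measure $\nu$ has a H\"older weight $\omega>0$ such that the operators
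\[
L_sf(y)=\sum_{\sigma z=y}\omega(z)e^{-s\tau^+(z)}f(z)
\]
satisfy $L_01=1$ and $L_0^*\nu=\nu$. Write $\omega_n=\prod_{k<n}\omega\sigma^k$. By \cite[Ch.~2 and 4]{PP} there is $\theta<1$ such that, for $|\operatorname{Re}s|\le1$,
\begin{align}
|L_s^nf|_\alpha&\le Ce^{C|\operatorname{Re}s|n}\bigl((1+|s|)\|f\|_\infty+\theta^n|f|_\alpha\bigr),\label{LY}\\
\|L_0^nf-\textstyle\int f\,d\nu\|&\le C\theta^n\|f\|.\label{gap}
\end{align}

\subsection{From transfer operators to rates}

The next proposition collects standard arguments of \cite{Pol1}, \cite{Dol1} and \cite{PS}. We include the proof because we need a logarithmic loss in the hypothesis.

\begin{proposition}\label{rates}
Let $k\ge0$ and $\kappa=1/(1+k)$. Suppose that for all large $|b|$, all $n$ and all $f$,
\begin{equation}\label{hyp}
\|L_{ib}^nf\|_{L^1(\nu)}\le C|b|^C\exp\bigl(-cn(\log|b|)^{-k}\bigr)\|f\|.
\end{equation}

(a) Correlations of H\"older functions for the suspension of $\nu$ are $O(e^{-ct^\kappa})$, uniformly on bounded sets of such functions.

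Suppose in addition that $\nu$ gives the measure of maximal entropy $h$ of the flow.

(b) The number of primitive closed orbits of length at most $T$ is $\mathrm{li}(e^{hT})+O(e^{hT-cT^\kappa})$.

(c) If $k=0$, $\psi$ is a real H\"older function and $y\in\Sigma^+$, then the numbers $\tau_{|u|}(uy)+\psi(uy)$ are $e^{-cT}$-dense in $[T,\infty)$ for all large $T$.
\end{proposition}

\begin{proof}
We have $|L_{ib}^{2n}f|\le L_0^n|L_{ib}^nf|$. By (\ref{LY}) and (\ref{gap}), the bound (\ref{hyp}) therefore holds for the supremum norm, with other constants. By (\ref{LY}) it then holds for $\|\cdot\|$. Apply the two-constants theorem to the subharmonic function $\log\|L_s^n\|-Cn|\operatorname{Re}s|$ on each half of the disc $|s-ib|\le1$. It shows that a bound of the same form holds for $\|L_s^n\|$ when $\operatorname{Im}s=b$ is large and $s$ lies in
\[
\Omega=\bigl\{s:\ -c\log^{-k}(2+|\operatorname{Im}s|)\le\operatorname{Re}s\le1\bigr\}.
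\]
(For $\operatorname{Re}s>0$ use also $\tau>0$.) If $L_{ib}$ had spectral radius $1$ for some $b\ne0$, then $b\tau^+$ would be cohomologous to a constant modulo $2\pi$ \cite[Ch.~4]{PP}. So would its integer multiples, which we have excluded. Hence the spectral radius is less than $1$ for every $b\ne0$.

To each statement we attach a measure $m$ on a half-line. Its Laplace transform $\hat m$ will be holomorphic on $\Omega$, for small $c$, except for a simple pole at $0$, and polynomially bounded at infinity. In each case the pole comes from the leading eigenvalue of $L_s$, as in \cite{Pol1} and \cite[Ch.~6]{PP}.

In (a) the density of $m$ is, for large $t$, the correlation integral of $f_1$ and $f_2$. Sorting orbit segments by their number of returns to the base gives
\[
\hat m(s)=\sum_{n\ge0}\int F_1\cdot F_2\sigma^n\cdot e^{-s\tau_n}\,d\nu,
\]
where $F_1,F_2$ are entire in $s$ and have H\"older norm $O(1+|s|)$ on $\Sigma$. Let $j=\lfloor n/2\rfloor$. Up to an exponentially small error, $F_i\sigma^j$ is a function $\tilde F_i$ of the future. The $n$-th term becomes $\int\tilde F_2e^{-s\tau_j}L_s^{n-j}(L_0^j\tilde F_1)\,d\nu$, and $\|L_0^j\tilde F_1\|=O(1+|s|)$. The residue is the product of the means of $f_1$ and $f_2$.

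In (b) let $m=\sum\ell e^{-hj\ell}\delta_{j\ell}$, summed over $j\ge1$ and the lengths $\ell$ of primitive orbits. Then $\hat m=-\frac d{ds}\sum Z_n/n$, where $Z_n(s)=\sum_{\sigma^ny=y}e^{-(h+s)\tau_n(y)}$. Ruelle's lemma (see \cite{PS}) gives $|Z_n(s)|\le C(1+|s|)\sum_{j\le n}\theta_1^j\|L_s^{n-j}\|$ with $\theta_1<1$. The residue is $1$.

In (c) let $m=\sum_ue^{-ht_u}\delta_{t_u}$, where the $t_u$ are the given numbers. Then $\hat m(s)=\sum_nL_s^n(fe^{-s\psi})(y)$ for a H\"older function $f>0$. The residue is positive.

Let $r$ be the residue, and let $m_B$ be the convolution of $m$ with the Gaussian density whose Laplace transform is $e^{s^2/B^2}$. Thus
\[
m_B(t)=\frac1{2\pi i}\int_{\operatorname{Re}s=1}\hat m(s)e^{st+s^2/B^2}\,ds.
\]
For $B\ge t$, move the part $|\operatorname{Im}s|\le B^2$ of the contour to the left within $\Omega$. This gives
\[
m_B(t)=r+O\bigl(B^Ce^{-ct(\log B)^{-k}}+B^{-1}\bigr).
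\]
Take $B=e^{c'T^\kappa}$ with $c'$ small. Then $m_B=r+O(B^{-1})$ on $[T/2,2T]$. Statement (a) follows because the correlation integral is H\"older in $t$. In (b) and (c) the measure $m$ is positive, and the Gaussian is negligible outside an interval of length $B^{-1/2}$. This gives (c) at once. In (b) it gives $\int_0^Te^{ht}dm=h^{-1}e^{hT}(1+O(B^{-1/2}))$, and partial summation completes the proof.
\end{proof}

\subsection{Spaces which do not mix exponentially}

In a polyhedron, define the \textit{angle} of a geodesic at a vertex $v$ to be the distance in the link between its two directions. It is at least $\pi$. If it exceeds $\pi$, then all nearby geodesics pass through $v$, because a neighborhood of $v$ is a cone over the link \cite[I.5.7]{BH}. So a vertex whose link has diameter greater than $\pi$ is a bottleneck.

A geodesic splits into loops at a bottleneck, as a geodesic on a translation surface splits into saddle connections (cf.\ \cite{CP}). Its length does not depend on the order of the loops, and so few lengths occur.

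\begin{proof}[Proof of Theorem \ref{general}(b)]
Let $v$ be a bottleneck. By Baire's theorem there is an open set $\mathcal O$, containing some $g_0$ with $g_0(0)=v$, in which every $g$ meets $v$ at time $\pm d(g(0),v)$. Every sequence containing a suitable word $a$ codes an orbit which enters $\mathcal O$. Under $\nu$, the probability that $a$ does not occur among $n$ consecutive symbols is exponentially small. Hence
\[
\mu\{g:\ v\notin g([0,m])\}\le Ce^{-c_0m}.
\]
Let $T$ be large and $m=\varepsilon\log T$, with $\varepsilon$ small and fixed. Call $g$ \textit{good} if the set of $t\in[0,T]$ with $v\notin g([t,t+m])$ has length at most $T^{1-c_0\varepsilon/2}$. By Markov's inequality the measure of the good set tends to $1$.

Between two visits to $v$ during $[0,T]$, a good geodesic is a concatenation of first return loops at $v$. Those longer than $2m$ have total length at most $2T^{1-c_0\varepsilon/2}$. There are at most $e^{Ct}$ finite sequences of geodesic loops at $v$ of total length at most $t$. In particular there are at most $T^{2C\varepsilon}$ loops of length at most $2m$, and each is used at most $CT$ times. So the time between the two visits lies in a set $S_T$, independent of $g$, with
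\begin{equation}\label{few}
\#S_T\le(CT)^{T^{2C\varepsilon}}\exp\bigl(CT^{1-c_0\varepsilon/2}\bigr)\le\exp(T^{\kappa_0}),\qquad\kappa_0<1.
\end{equation}

Put $\delta=\frac18\exp(-T^{\kappa_0})$ and $f(g)=\chi(g)\max(0,1-d(g(0),v)/\delta)$. Here $\chi:GY\to[0,1]$ is a fixed Lipschitz function, supported in $\mathcal O$ and equal to $1$ near $g_0$. Since $\mu$ is invariant and has full support, $\int f\,d\mu\ge c\delta$. By invariance,
\[
\rho(t):=\int f(g)f(t\cdot g)\,d\mu=\int\!\!\int_1^2f(s\cdot g)f\bigl((s+t)\cdot g\bigr)\,ds\,d\mu .
\]
Let $I$ be the set of $t\in[T-4,T-3]$ at distance more than $2\delta$ from $S_T$. Its length is at least $1/2$. For $t\in I$ the integrand vanishes when $g$ is good. For any $g$, its integral over $s$ and $t$ is $O(\delta^2)$. Hence $\rho(t)=o(\delta^2)$ for some $t\in I$. As $f$ is $C/\delta$-Lipschitz, $R_\mu(t)\ge c\delta^4$. The flow is Lipschitz for bounded times, so also $R_\mu(T)\ge c\delta^4$. This proves the first assertion.

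For the second, give each point $y=\sigma^ny$ the weight $e^{-h\tau_n(y)}$. It is comparable to $\nu[y_0\dots y_{n-1}]$, where $\nu$ gives the measure of maximal entropy, and the total weight is at least $c$. The weights are invariant under $\sigma$, so the argument leading to (\ref{few}) applies to them. It shows that half of the total weight is carried by points whose periods $\tau_n(y)$ take at most $\exp(n^{\kappa_0})$ values, for some $\kappa_0<1$. One value $T\in[cn,Cn]$ is thus taken by at least $c\exp(hT-n^{\kappa_0})$ points. By (S1), at most $Cn$ of them code the same closed geodesic. Only $O(e^{hT/2})$ closed geodesics of length $T$ are not primitive. So for any fixed $\kappa_0'>\kappa_0$ and large $n$, the function $N$ jumps at $T$ by at least $\exp(hT-T^{\kappa_0'})$. Since $\mathrm{li}$ is continuous, the assertion follows.
\end{proof}

\section{Hyperbolic planes and exponential mixing}\label{secexp}

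We consider the following condition on a suspension.
\begin{description}
\item[Condition (N)] There is $C_0$ such that, for every word $w$, the maximum of $|\Delta(p,p';y,y')|$ over all $p,p'$ and all $y,y'\in[w]$ lies between $C_0^{-1}e^{-\tau(w)}$ and $C_0e^{-\tau(w)}$.
\end{description}
The next proof is Dolgopyat's \cite{Dol1}, carried out on cylinders as in \cite{Nau} and \cite{Sto}. It needs no smooth structure.

\begin{proposition}\label{dolgo}
Condition (N) implies (\ref{hyp}) with $k=0$, for every $\nu$.
\end{proposition}

\begin{proof}
Put $d=C_0|b|D$. Let $\mathcal P$ be the partition of $\Sigma^+$ into the cylinders $[w]$, where $w$ is shortest with $C_0|b|e^{-\tau(w)}\le1$. Call a pair $(f,H)$ \textit{admissible} if $H>0$, $|f|\le H$ and, for $y,y'$ in the same element of $\mathcal P$,
\begin{equation}\label{cone}
|f(y)-f(y')|\le E\,d(y,y')^\alpha H(y),\qquad\Bigl|\log\frac{H(y)}{H(y')}\Bigr|\le E\,d(y,y')^\alpha .
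\end{equation}
We choose first $E$ large, then $n$ large, and then $\delta>0$ small, all independent of $b$.

\begin{claim}
If $(f,H)$ is admissible, there is $H'$ such that $(L_{ib}^nf,H')$ is admissible and $\int H'^2d\nu\le(1-c)\int H^2d\nu$.
\end{claim}

Prefixing a word $u$ of length $n$ contracts $d$ by the factor $e^{-n\min\tau}$ at least. So $f(u\,\cdot)$ and $H(u\,\cdot)$ satisfy (\ref{cone}) with $E$ replaced by a number which is as small as we please. By (\ref{onesided}) and (N), the function $b\tau_n(u\,\cdot)$ is $1$-Lipschitz for $d$ on each element of $\mathcal P$.

Fix $P=[w]\in\mathcal P$, and take $p,p',y,y'$ realizing the maximum in (N). Let $u,u'$ be the last $n$ letters of $p,p'$, and put $\psi=\tau_n(u\,\cdot)-\tau_n(u'\,\cdot)$. The upper bound in (N), for the words $uw$ and $u'w$, shows that $\psi(y)-\psi(y')$ differs from $\Delta(p,p';y,y')$ by at most $2C_0e^{-n\min\tau-\tau(w)}$. Hence
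\[
c_1\le|b\psi(y)-b\psi(y')|\le2,
\]
with $c_1$ independent of $n$. Let $A_u,A_{u'}$ be the terms of $L_{ib}^nf$ given by $u,u'$, and $B_u,B_{u'}$ those of $L_0^nH$.

If $|f(uy)|\le H(uy)/2$, then $|A_u|\le\frac34B_u$ on $P$, and the same holds for $u'$. If neither inequality holds at $y$, the arguments of $f(u\,\cdot)$ and $f(u'\,\cdot)$ are almost constant on $P$. The angle between $A_u$ and $A_{u'}$ is then at least $c_1/4$ at $y$ or at $y'$. It is at least $c_1/8$ on a $d$-ball of fixed radius about that point. The ratio $B_u/B_{u'}$ varies on $P$ by a bounded factor. In all cases, therefore, there are a $d$-ball $P'\subset P$ of fixed radius and a word $u_P\in\{u,u'\}$ with
\[
|A_u+A_{u'}|\le B_u+B_{u'}-\delta B_{u_P}\quad\text{on }P'.
\]
Let $\chi$ equal $1-\delta$ on the sets $u_PP'$ and $1$ elsewhere. Put $H'=L_0^n(\chi H)$. Then $|L_{ib}^nf|\le H'$. For small $\delta$, each $\log\chi(u\,\cdot)$ has H\"older constant at most $1$ for $d$ on each $P$. Estimating term by term, $(L_{ib}^nf,H')$ satisfies (\ref{cone}) with a constant independent of $E$ and $n$. We take $E$ to be this constant.

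By the Cauchy--Schwarz inequality, $H'^2\le L_0^n(\chi^2)L_0^n(H^2)$. The first factor is at most $1$, and at most $1-c$ on each $P'$. The second varies by a bounded factor on each $P$. Finally $\nu(P')\ge c\nu(P)$, since the word defining $P'$ exceeds $w$ by boundedly many letters. Integration proves the claim.

The proposition follows by iterating the claim, starting from $(f,\|f\|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(a)]
By (S2), (S3) and propositions \ref{rates} and \ref{dolgo}, it suffices to verify (N). In (\ref{cross}) take $o$ near the four geodesics at time $0$. The four distances are bounded below, and $d_o(\xi,\xi')\le Ce^{-\tau(w)}$ when $y,y'\in[w]$. The triangle inequality gives the upper bound.

By Baire's theorem there is a symbol $a$ whose flow box has image with non-empty interior. Lift this image to $GX$, near a point $o$. There are then open sets $U,V\subset\partial X$ such that the pasts of $a$ realize every point of $U$ and the futures in $[a]$ realize every point of $V$. Fix $\eta\in U$ and $\xi\in V$.

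Given $w$, add boundedly many letters to obtain a word $a\cdots w\cdots a$. The sequences containing this word at a given place realize all pairs in $U\times\gamma V$, for some $\gamma\in\Gamma$. The geodesic from $\eta$ to $\gamma\xi$ passes near $o$ and, a time $T=\tau(w)+O(1)$ later, near $\gamma o$. Choose a hyperbolic plane containing it. Identify this plane with the upper half-plane so that $\eta=\infty$, $\gamma\xi=0$, and the two passages occur at $i$ and $ie^{-T}$. For a small fixed $\delta$, the ideal points $\eta'=1/\delta$ and $\xi'=\delta e^{-T}$ lie in $U$ and $\gamma V$. By (\ref{cross}), the corresponding value of $|\Delta|$ is $2|\log(1-\delta^2e^{-T})|\ge ce^{-\tau(w)}$.
\end{proof}

The following lemma is the hyperbolic form of an argument of Ballmann and Brin \cite{BB}.

\begin{lemma}\label{planes}
Let $Y$ be a negatively curved polyhedron of dimension two. All vertex links have diameter $\pi$ if and only if every geodesic of $X$ lies in a hyperbolic plane.
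\end{lemma}

\begin{proof}
A geodesic in a hyperbolic plane has angle $\pi$ at every vertex, which gives one implication. Assume that all vertex links have diameter $\pi$. In the link of any point, a geodesic path of length $\pi$ lies in a cycle of length $2\pi$. To see this, prolong it slightly, join its ends by a shortest path, and use that there are finitely many cycles.

Let a segment start inside a triangle. The first vertex on it can be avoided by moving its initial point, since the angle there is exactly $\pi$. So segments which avoid the vertices and end inside triangles are dense. By the Arzel\`a--Ascoli theorem it suffices to put each of these in a plane.

Such a segment lies in an isometric copy of the closed $r$-neighborhood of a segment in $\mathbb H^2$, for small $r$. The boundary of this neighborhood is strictly convex, so it meets the $1$-skeleton in finitely many points. At these points the embedding extends locally, by the statement about cycles. At the other boundary points it extends uniquely. Thus $r$ can be increased. A local isometry from a convex set into $X$ is an isometric embedding, and $X$ is complete. So the embedding extends to $\mathbb H^2$.
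\end{proof}

\section{Straight geodesics and closed geodesics}\label{secstraight}

In this section and the next, $Y$ is a negatively curved polyhedron of dimension two. We fix $g_0\in GY$ having angle greater than $\pi$ at the vertex $v=g_0(0)$, and a neighborhood $\mathcal O$ of $g_0$. Points of the upper half-plane $\mathbb H^2$ are written $z=(z_1,z_2)$, and $\iota(z)=z/|z|^2$. Recall that a compact set $E\subset\mathbb R$ with more than one point is \textit{uniformly perfect} if, for each $u\in E$ and each small $r$, it has a point whose distance from $u$ lies in $[cr,r]$.

\begin{proposition}\label{tips}
There exist subsets $\mathcal T^\pm$ of $\{z\in\mathbb H^2:|z|\le1/100\}$, uniformly perfect sets $E^\pm\subset[-1/100,1/100]$ containing $0$, and constants $\ell_0$, $C_0>1$ and $0<\lambda<1$ with the following properties.

(a) For $x\in\mathcal T^-$ and $z\in\mathcal T^+$ there is a closed geodesic of length $\ell_0+d(\iota x,z)$ whose orbit meets $\mathcal O$.

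(b) If $\varepsilon$ is small, $u\in E^\pm$ and $0<t\le\varepsilon^{C_0}$, then there is $z\in\mathcal T^\pm$ with $|z_1-u|\le\varepsilon$ and $|z_2-t|\le\varepsilon t$.

(c) $\lambda\mathcal T^+\subset\mathcal T^+$.
\end{proposition}

A geodesic is \textit{straight} if it avoids the vertices and crosses the edges transversally. A \textit{gallery} is a sequence of triangles in which consecutive ones are distinct and adjacent along an edge. It can be developed in $\mathbb H^2$. A line which crosses the developed edges in order, at interior points, \textit{follows} the gallery and defines a straight geodesic in $Y$. We begin with a horseshoe of straight geodesics, obtained by a closing argument as in \cite{Kat}.

\begin{lemma}\label{horse}
There are a triangle of $Y$, developed with the point $i$ in its interior, and two closed galleries based at it, with orientation preserving holonomies $\phi_1(z)=\lambda z$ and $\phi_2$. There are also closed intervals $F\ni0$ and $P\ni\infty$ of $\partial\mathbb H^2$, with $F,\iota P\subset[-1/100,1/100]$, such that:

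(i) $\phi_1F,\phi_2F$ are disjoint subsets of $\operatorname{Int}F$, and $\phi_1^{-1}P,\phi_2^{-1}P$ are disjoint subsets of $\operatorname{Int}P$;

(ii) every line from $P$ to $F$ crosses the base triangle near $i$, and every line from $P$ to $\phi_jF$ then follows the $j$-th gallery.

The two galleries may be taken as long as we please.
\end{lemma}

\begin{proof}
By geodesic completeness, an edge of a triangle lies in at least two triangles. At each edge fix a permutation of these triangles without fixed points. This defines, almost everywhere, a flow of straight geodesics on the unit vectors of the triangles. It preserves the finite Liouville measure (cf.\ \cite{BB}). The vectors whose trajectory comes within $\delta$ of a vertex during a given unit interval of time have measure $O(\delta)$. So, for some $\delta>0$, a set of vectors of positive measure has the following property: the footpoint is $\delta$-far from the $1$-skeleton, and at each time $t\in\mathbb R$ the trajectory is $\delta e^{-|t|/2}$-far from the vertices.

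Let $r$ be much smaller than $\delta$. Choose a part $\Lambda$ of this set which has positive measure and diameter much smaller than $r$. Develop its triangle so that $\Lambda$ lies near the downward vector at $i$. Put $F=[-r,r]$ and $P=\iota F$. By Poincar\'e recurrence there are $e_1,e_2\in\Lambda$, with distinct forward and distinct backward endpoints in $\partial\mathbb H^2$, each of which returns to $\Lambda$ arbitrarily close to itself at arbitrarily large times. Such a return of $e_j$, at time $T$, gives a closed gallery with holonomy $\phi_j$. As $T\to\infty$, the intervals $\phi_jF$ and $\phi_j^{-1}P$ shrink to the endpoints of $e_j$. This gives (i).

A line from $P$ to $\phi_jF$ passes within $Cr$ of the two ends of the developed trajectory. Consider a segment of $X$ whose ends are within $Cr$ of those of the lifted trajectory. By comparison, at time $t$ it is within $Cr(e^{-t}+e^{t-T})$ of the trajectory, and so it avoids the vertices. By connectedness all these segments follow the same gallery. This gives (ii). Finally we replace $\phi_j$ by $\phi_j^2$, and conjugate by an isometry near the identity which takes the fixed points of $\phi_1$ to $0$ and $\infty$.
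\end{proof}

\begin{proof}[Proof of Proposition \ref{tips}]
For a word $w=j_1\dots j_n$ in $1,2$ put $\phi_w=\phi_{j_1}\cdots\phi_{j_n}$. By lemma \ref{horse}, every line from $P$ to $\phi_wF$ follows the concatenated gallery. Let $E^+\subset F$ be the attractor of $\phi_1,\phi_2$, and $\iota E^-\subset P$ that of $\phi_1^{-1},\phi_2^{-1}$. Both are uniformly perfect, by bounded distortion. Let $\hat F,\hat P$ be the half-planes over $F,P$. We will use that for any $\xi,\eta\in\partial X$ there are $\gamma_n\in\Gamma$ with $\gamma_no\to\xi$ and $\gamma_n^{-1}o\to\eta$.

\begin{claim}
There are $q\in\hat F$, a vertex $v^+$ and an open set $B^+$ of directions at $v^+$ with the following property. Every line from $P$ through $q$ runs straight from the base triangle, along one fixed gallery, and reaches $v^+$ at $q$. The direction from which it arrives is at distance greater than $\pi$ from all of $B^+$.
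\end{claim}

The galleries starting at the base triangle have countably many developed vertices. Choose $p\in\iota E^-$ which is not an endpoint of a line through two of them. The lines from $p$ to $F$ share an infinite backward gallery. Their lifts to $X$ therefore have a common backward endpoint $\eta$.

Let $\xi$ be the forward endpoint of an extension of one of these lifts, coming from a line to $\operatorname{Int}F$. Take $\gamma_n$ with $\gamma_no\to\xi$ and $\gamma_n^{-1}o\to\bar g_0(-\infty)$, where $\bar g_0$ lifts $g_0$. For large $n$, the geodesic from $\eta$ to $\gamma_n\bar g_0(1)$ crosses the base triangle along a line from $p$ to $\operatorname{Int}F$. Later it passes through $\gamma_n\bar g_0(0)$ with angle greater than $\pi$.

Let $v^+$ be the first vertex on it, developed at $q_0$. If the angle at $v^+$ were $\pi$, we could unfold along a path of length $\pi$ in the link and place the next vertex on the same line. This contradicts the choice of $p$. So the angle exceeds $\pi$. The required property then holds for $q_0$ and all lines through $q_0$ from a neighborhood of $p$. This neighborhood contains $\phi_w^{-1}P$ for suitable arbitrarily long words $w$, and $q=\phi_wq_0$ proves the claim.

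Let $\mathcal T^+$ be the set of all $\phi_wq$. Then (c) holds. Reversing time, we obtain $v^-$, $B^-$ and a set $\iota\mathcal T^-\subset\hat P$.

The line through $\iota x\in\hat P$ and $z\in\hat F$ goes from $P$ to $F$. So its segment from $\iota x$ to $z$ defines a geodesic from $v^-$ to $v^+$. Using the sequences $\gamma_n$ again, fix two further segments. The first leaves $v^+$ in a direction of $B^+$ and ends at $v$, after closely following $g_0$ for a long negative time. The second leaves $v$, closely following $g_0$ for a long positive time, and arrives at $v^-$ from a direction of $B^-$. The three segments meet at angles greater than $\pi$. They form a closed geodesic whose orbit meets $\mathcal O$, and (a) follows.

We prove (b) for $\mathcal T^+$, the other case being symmetric. Let $\beta_p$ be the Busemann function of $p$ vanishing at $i$, so that $\beta_\infty(z)=-\log z_2$. On the one-sided full shift on $1,2$ put
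\[
p(y)=\lim_n\phi_{y_0}^{-1}\cdots\phi_{y_n}^{-1}\infty,\qquad\tau(y)=\beta_{p(\sigma y)}(\phi_{y_0}i),\qquad\psi(y)=\beta_{p(y)}(q).
\]
These functions are H\"older, and $\tau>0$ because the galleries are long. For this roof, $\Delta$ is the logarithmic cross ratio of $p(y),p(y')$ and two points $u,u'\in E^+$ determined by the pasts. So $|\Delta|$ is comparable to $|\iota p(y)-\iota p(y')|\,|u-u'|$. By bounded distortion, $\iota p([w])$ has diameter comparable to $e^{-\tau(w)}$. Hence (N) holds.

By the cocycle identity, $\beta_\infty(\phi_wq)$ is the sum of $\psi$ and the $|w|$-th Birkhoff sum of $\tau$, evaluated at the reverse of $w$ followed by $111\dots$. Passing to $\tau^+$ only changes $\psi$ and adds a constant. Propositions \ref{dolgo} and \ref{rates}(c) now show that the numbers $-\log z_2$, $z\in\mathcal T^+$, are $e^{-cT}$-dense in $[T,\infty)$.

Given $u$ and $\varepsilon$, choose a word $w$ such that $\phi_wF$ contains $u$ and has length at most $\varepsilon$. Choose $k$ with $\lambda^k\le\varepsilon^2$. We may take $|w|$ and $k$ to be $O(\log(1/\varepsilon))$. For $z\in\mathcal T^+$, the point $\phi_w(\lambda^kz)\in\mathcal T^+$ lies over $\phi_wF$. The pole of $\phi_w$ lies in $P$, so its height is $|\phi_w'(0)|\lambda^kz_2(1+O(\varepsilon^2))$. Now (b) follows from the density of the heights $z_2$.
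\end{proof}

\section{The lengths of short closed geodesics}\label{seclengths}

\begin{theorem}\label{lengths}
There is $C$ such that, for every large $b$, some closed geodesic whose orbit meets $\mathcal O$ has length $\ell$ satisfying
\[
\ell\le C\log\log b\quad\text{and}\quad|b\ell|_{2\pi}\ge\tfrac14(\log b)^{-3}.
\]
\end{theorem}

We will form a signed sum of distances from $z$ to about $(\log b)^3$ points. It will be much smaller than $1/b$ at one height and larger than $1/b$ at another. At some intermediate height it has size $1/b$.

For $x,z\in\mathbb H^2$ we have $\cosh d(\iota x,z)=(1-2x_1z_1+|x|^2|z|^2)/(2x_2z_2)$. For $u\ge1$, the mean of $\log(2u-2\cos\varphi)$ over $\varphi$ is $\operatorname{arccosh}u$. Hence $d(\iota x,z)=k(x,z)-\log x_2-\log z_2$, where
\begin{equation}\label{kernel}
k(x,z)=\frac1{2\pi}\int_0^{2\pi}\log\bigl(1-2x_1z_1-2x_2z_2\cos\varphi+|x|^2(z_1^2+z_2^2)\bigr)\,d\varphi .
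\end{equation}
For $|x|\le1/100$, this function of $z$ is holomorphic and bounded by $1$ on the complex bidisc $|z_1|,|z_2|\le10$. For a homogeneous polynomial $p$ on $\mathbb R^2$, let $\|p\|$ be its maximum modulus on the unit circle.

\begin{lemma}\label{moments}
Let $G(z)=\sum c_xk(x,z)$ be a finite real combination, and let $G_n$ be the part of degree $n\ge1$ of its Taylor series at $0$. If $p$ is homogeneous of degree $n$ and even in the second variable, then
\[
\Bigl|\sum c_xp(x)\Bigr|\le C^n\|p\|\,\|G_n\|.
\]
\end{lemma}

\begin{proof}
Extend $p$ and $G_n$ to polynomials on $\mathbb R^3$ invariant under rotation about the first axis. Put $x^\varphi=(x_1,x_2\cos\varphi,x_2\sin\varphi)$, and let $T_n$ be the Chebyshev polynomials. We have $\log(1-2tr+r^2)=-2\sum T_n(t)r^n/n$. So for $z\in S^2$,
\[
G_n(z)=-\frac1{n\pi}\sum c_x\int_0^{2\pi}|x|^nT_n\bigl(\langle x^\varphi,z\rangle/|x|\bigr)\,d\varphi .
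\]
Gegenbauer's connection formula \cite[Section 7.1]{AAR} expands $T_n$ in Legendre polynomials:
\[
T_n=\frac n2\sum_{0\le j\le n/2}\frac{(-\frac12)_j\,(n-j-1)!\,(n-2j+\frac12)}{j!\,(\frac12)_{n-j+1}}\,P_{n-2j}.
\]
Every coefficient is non-zero and at least $C^{-n}$ in absolute value. On $S^2$, the polynomial $p$ is a sum of spherical harmonics of degrees $n-2j$. By the Funk--Hecke formula there is $\tilde p$ with $\|\tilde p\|_{L^2(S^2)}\le C^n\|p\|$ and
\[
p(x)=\int_{S^2}|x|^nT_n\bigl(\langle x,z\rangle/|x|\bigr)\,\tilde p(z)\,dz\qquad(x\in\mathbb R^3).
\]
Averaging over the points $x^\varphi$ gives $\sum c_xp(x)=-\frac n2\int_{S^2}G_n\tilde p$.
\end{proof}

A uniformly perfect set $E$ has positive capacity, and its Green function is H\"older continuous (see \cite{Pom}, \cite{Lit}). The Bernstein--Walsh inequality therefore gives a constant $C_1$ with the following property.
\begin{description}
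\item[Condition (M)] A polynomial of degree at most $n$, $n\ge2$, which is bounded by $1$ on $E$ is $n^{C_1}$-Lipschitz on the $n^{-C_1}$-neighborhood of $E$. It is bounded by $C_1^n$ on the unit disc.
\end{description}
We fix $C_1\ge1$ valid for $E^+$, $E^-$ and $[0,1]$.

\begin{proof}[Proof of Theorem \ref{lengths}]
Put
\[
J=\log b,\qquad\varepsilon=J^{-C_1-5},\qquad\beta=\varepsilon^{C_0}.
\]
Let $\eta$ be the power of $\lambda$ in $(\lambda/J,1/J]$. Let $K=\lfloor J/(C_2\log J)\rfloor$, where the large constant $C_2$ is fixed in Step 2. For $0<t\le\beta$ put
\[
R_t=\{(\eta u,\eta s):\ u\in E^+,\ 0\le s\le t\}.
\]

\smallskip\noindent\textit{Step} 1: \textit{a set whose signed sums are detected in degree $5K$.}
Choose $u_0,\dots,u_K\in E^-$ maximizing the modulus of the Vandermonde determinant. Their Lagrange polynomials $\Lambda_j$ are then bounded by $1$ on $E^-$. Put $\rho=1-20/K^2$ and $t_i=\beta\rho^{i/2}$, for $0\le i\le I=\lfloor K^2\log K/20\rfloor$. Note that $t_i\ge\beta/K$. Use proposition \ref{tips}(b) to choose a point of $\mathcal T^-$ near each $(u_j,t_i)$. Let $\mathcal X$ be the family of these points. Then
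\begin{equation}\label{size}
cK^3\log K\le\#\mathcal X\le J^3 .
\end{equation}

Let $(c_x)\in\{-1,0,1\}^{\mathcal X}$ be non-zero. Among the indices $(j,i)$ in its support choose one with $i$ minimal. Define a polynomial $\Phi$ of degree $2K-2$ by
\[
\Phi(\cos\varphi)=\Bigl(\frac{\sin(K\varphi/2)}{K\sin(\varphi/2)}\Bigr)^4 .
\]
Then $\Phi(1)=1$ and $0\le\Phi(t)\le\min\bigl(1,4K^{-4}(1-t)^{-2}\bigr)$ on $[0,1]$. Since $1-\rho^l\ge\frac12\min(1,20l/K^2)$,
\[
\sum_{l=1}^I\Phi(\rho^l)\le\frac{16}{400}\sum_{l\ge1}l^{-2}+16K^{-4}I\le\frac14 .
\]
Put $Q(x)=\Lambda_j(x_1)\Phi(x_2^2/t_i^2)$. If the points of $\mathcal X$ were exactly the $(u_{j'},t_{i'})$, the last estimate would give $|\sum c_xQ(x)|\ge3/4$. By (M), passing to the actual points changes the sum by $O(J^{3+C_1}\varepsilon)$. Hence
\begin{equation}\label{peak}
\Bigl|\sum c_xQ(x)\Bigr|\ge\frac12 .
\end{equation}
The polynomial $Q$ is even in $x_2$ and has degree at most $5K$. Its homogeneous parts have norm at most $J^{CK}$, with $C$ independent of $C_2$.

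\smallskip\noindent\textit{Step} 2: \textit{every signed sum is large on $R_\beta$.}
Suppose in addition that $\sum c_x=0$, and let $G=\sum c_xk(x,\cdot)$. The constant term of $Q$ does not contribute to (\ref{peak}). So lemma \ref{moments} gives $n\le5K$ with $\|G_n\|\ge J^{-CK}$.

Let $m=\max_{R_\beta}|G|$, and suppose $m\le1$. On the bidisc of radius $10$ we have $|G|\le J^3$. Apply the two-constants theorem twice. First use it in $z_1$, for the set $\eta E^+$ in the disc of radius $2\eta$. Then use it in $z_2$, for the segment $[0,\eta\beta]$ in the disc of radius $2\eta\beta$. After rescaling, both configurations are independent of $b$. We obtain $|G|\le J^3m^c$ on the bidisc $|z_1|\le\eta$, $|z_2|\le\eta\beta$. Cauchy's estimates give $\|G_n\|\le(n+1)(\eta\beta)^{-n}J^3m^c$.

Comparing the two bounds, $m\ge J^{-C_3K}$, with $C_3$ independent of $C_2$. Take $C_2=2C_3$. Then
\begin{equation}\label{large}
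\max\nolimits_{R_\beta}|G|\ge b^{-1/2}.
\end{equation}

\smallskip\noindent\textit{Step} 3: \textit{some signed sum is small at a lower height.}
Let $A$ be a large constant and $\beta'=J^{-A}<\beta$. For $S\subset\mathcal X$, the coefficient of $z_1^az_2^{a'}$ in $\sum_{x\in S}k(x,z)$ is at most $J^310^{-a-a'}$ in modulus. On the region $|z_1|\le\eta$, $|z_2|\le\beta'$, the terms with $a>2J/\log J$ or $a'>2J/(A\log J)$ contribute $O(J^3b^{-2})$. There remain at most $CJ^2/(A\log^2J)$ coefficients.

Record $\#S$, and record these coefficients to accuracy $b^{-2}$. The number of possible records is at most
\[
\exp\bigl(CJ^3/(A\log^2J)\bigr).
\]
By (\ref{size}), the number of subsets is at least $\exp(cJ^3/\log^2J)$, with $c$ independent of $A$. Fix $A$ so large that two distinct subsets have the same record. The difference of their indicator functions is a non-zero $(c_x)$ with $\sum c_x=0$. The corresponding $G$ satisfies (\ref{large}) and
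\begin{equation}\label{small}
|G(z)|\le CJ^3b^{-2}\quad\text{for }|z_1|\le\eta,\ |z_2|\le\beta'.
\end{equation}

\smallskip\noindent\textit{Step} 4: \textit{an intermediate height.}
Let $\hat G$ be the Taylor polynomial of $G$ of degree $\lfloor J\rfloor$. On the unit bidisc, $|G-\hat G|=O(J^3b^{-2})$. The function $t\mapsto b\max_{R_t}|\hat G|$ is continuous. By (\ref{small}) and (\ref{large}), it is less than $1$ at $\beta'$ and greater than $1$ at $\beta$. Let $t$ be the least value at which it equals $1$. The maximum is then attained at a point $(\eta u,\eta t)$ with $u\in E^+$.

By proposition \ref{tips}(b) and (c), there is $z\in\mathcal T^+$ with $|z_1-\eta u|\le\varepsilon\eta$ and $|z_2-\eta t|\le\varepsilon\eta t$. Applying (M) in each variable gives $b|G(z)|=1+o(1)$. In the same way choose $z'\in\mathcal T^+$ near $(0,\eta\beta')$. By (\ref{small}), $b|G(z')|=o(1)$. Since $\sum c_x=0$,
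\[
b\sum_{x\in\mathcal X}c_x\Bigl[\bigl(\ell_0+d(\iota x,z)\bigr)-\bigl(\ell_0+d(\iota x,z')\bigr)\Bigr]=bG(z)-bG(z')=\pm1+o(1).
\]
By proposition \ref{tips}(a), the left side is a signed sum of at most $2J^3$ numbers $b\ell$, where each $\ell$ is the length of a closed geodesic meeting $\mathcal O$. One of them has $|b\ell|_{2\pi}\ge J^{-3}/4$. All the points involved have height at least $J^{-C}$, so $\ell\le C\log J$.
\end{proof}

\section{Proof of the main theorem}\label{secproof}

\begin{proposition}\label{stretched}
Let $Y$ be a negatively curved polyhedron of dimension two with a vertex link of diameter greater than $\pi$. Then for every $\nu$ the estimate (\ref{hyp}) holds for some $k$.
\end{proposition}

\begin{proof}
The geodesics having angle greater than $\pi$ at the given vertex $v$, at some time, form a non-empty open set. By (S1), one of them has a single preimage under $\Pi$. Call it $g_0$, parametrized so that $g_0(0)=v$. Let $a$ be a long central block of its code. The lifted geodesics coded by the sequences containing $a$ at a given place pass through a common point. By (\ref{cross}) and (\ref{onesided}),
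\begin{equation}\label{renewal}
\tau_{|u|}(uy)=\tau_{|u|}(uy')\quad\text{for all words }u\text{ and all }y,y'\in[a].
\end{equation}
By compactness, $g_0$ has a neighborhood $\mathcal O$ such that every code of an orbit meeting $\mathcal O$ contains $a$.

Call $w$ a \textit{loop} if $wa$ is admissible and begins with $a$. By (\ref{renewal}), $\ell(w)=\tau_{|w|}(wy)$ does not depend on $y\in[a]$. It is therefore the period of the orbit coded by $www\dots$, and it is additive under concatenation. As the shift is mixing, there are loops $w_0,w_1$ with $|w_1|=|w_0|+1$. By (S1) there is an integer $j_0$ such that the $j_0$-th iterate of every closed geodesic meeting $\mathcal O$ is coded by a loop $w$ with $|w|\ge|w_0|^2$.

Let $b$ be large and $J=\log b$; negative $b$ follow by complex conjugation. We first find loops $w,w'$ with
\begin{equation}\label{pair}
|w|=|w'|\le C\log J\quad\text{and}\quad|b\ell(w)-b\ell(w')|_{2\pi}\ge J^{-12}.
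\end{equation}
By Dirichlet's theorem there is a positive integer $q\le J^8$ with $|qb\ell(w_i)|_{2\pi}\le CJ^{-4}$ for $i=0,1$. Theorem \ref{lengths}, at the frequency $j_0qb$, gives a loop $w$ with $|w_0|^2\le|w|\le C\log J$ and $|qb\ell(w)|_{2\pi}\ge cJ^{-3}$. Let $w'$ be a concatenation of copies of $w_0$ and $w_1$ with $|w'|=|w|$. Then $|qb\ell(w')|_{2\pi}\le CJ^{-4}\log J$, and (\ref{pair}) follows.

Put $\|f\|_b=\max(\|f\|_\infty,|f|_\alpha/(Eb))$, with $E$ large. By (\ref{LY}), the powers of $L_{ib}$ are uniformly bounded in this norm. Let $\|f\|_b\le1$, $N=|w|$ and $n=\lceil C'J\rceil$, with $C'$ large. For $y\in[a]$, pair the terms of $L_{ib}^{n+N}f(y)$ given by the preimages $uwy$ and $uw'y$, where $|u|=n$. The two values of $f$ differ by at most $1/b$. Both $wy$ and $w'y$ lie in $[a]$, so by (\ref{renewal}) the two phases differ by exactly $b\ell(w)-b\ell(w')$. The smaller weights of the pairs have sum at least $ce^{-CN}$. Hence (\ref{pair}) gives
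\[
|L_{ib}^{n+N}f(y)|\le1-cJ^{-24}e^{-CN}+b^{-1}\le1-J^{-C}\qquad(y\in[a]).
\]
Elsewhere the left side is at most $1$. So its integral is at most $1-J^{-C}$, with a larger $C$.

By (\ref{gap}), after $n$ further steps a bound of this form holds in the supremum norm. By (\ref{LY}), after another $n$ steps it holds in $\|\cdot\|_b$. Thus
\[
\|L_{ib}^{3n+N}\|_b\le1-J^{-C}.
\]
Since $3n+N=O(J)$, iteration gives (\ref{hyp}) with $k=C+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from lemma \ref{planes} and theorem \ref{general}(a). In part (2) some vertex is a bottleneck, and theorem \ref{general}(b) gives the lower bounds. Propositions \ref{stretched} and \ref{rates}, with (S2) and (S3), give the upper bounds for any $\kappa_1<1/(1+k)$. Here $k$ is large enough to serve both for $\mu$ and for the Bowen--Margulis measure.
\end{proof}

\section{Applications}\label{secappl}

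\subsection{Cone surfaces}

Consider a closed surface with a hyperbolic metric having finitely many cone points, all of angle greater than $2\pi$. It admits a geodesic triangulation, and the link of a cone point is a circle of length greater than $2\pi$.

\begin{corollary}
If there is at least one cone point, the conclusions of theorem \ref{main}(2) hold.
\end{corollary}

Thus the theorems of Dolgopyat and of Pollicott and Sharp do not extend to $CAT(-1)$ surfaces. They fail as soon as there is a single cone point, however small its excess angle.

\subsection{Hyperbolic buildings}

In a hyperbolic building of dimension $n\ge2$, any two points lie in an apartment isometric to $\mathbb H^n$. If the building is locally finite, then every geodesic lies in a hyperbolic plane, by the Arzel\`a--Ascoli theorem. Theorem \ref{general}(a) gives the following.

\begin{corollary}
Let $Y$ be a compact quotient of a locally finite hyperbolic building of dimension at least two by a torsion-free discrete group. Then every Gibbs measure is exponentially mixing, and $N(T)=\mathrm{li}(e^{hT})+O(e^{(h-c)T})$ for some $c>0$.
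\end{corollary}

\subsection{Polyhedra of higher dimension}

Theorem \ref{general}(b) gives an obstruction in every dimension.

\begin{corollary}
Let $Y$ be a negatively curved polyhedron. If one Gibbs measure is exponentially mixing, or if $\mathcal E(T)=O(e^{(h-c)T})$ for some $c>0$, then every vertex link has diameter $\pi$.
\end{corollary}

In particular, the polyhedra with free $1$-simplices treated in \cite{CT} never mix exponentially.

\begin{remark}
In dimension at least three our results do not give a classification. We have no upper bound for the rate in the presence of a bottleneck. There are also polyhedra, such as cone manifolds with singular locus a totally geodesic submanifold of codimension two, which are not buildings although all their vertex links have diameter $\pi$. Their rate of mixing remains open. In dimension two we do not know whether $\log\log(1/R_\mu(t))/\log t$ has a limit in case (2).
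\end{remark}

\end{document}
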